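\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\lb}{\llbracket}\newcommand{\rb}{\rrbracket}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Spin}{Spin}

\begin{document}
\title{The existence h-principle for Dirac structures on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed manifold of dimension at least seven, every maximally isotropic subbundle of an exact Courant algebroid is homotopic to a Dirac structure. This holds for every \v{S}evera class and for both parities of the leaves. In these dimensions, Bott's obstruction to the integrability of plane fields therefore has no counterpart in Dirac geometry.

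The proof reduces the problem to finding a nonsingular flow along the fibres of a stratified map to the orthogonal group. The obstructions to such a flow are Euler characteristics, which we remove by surgery.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Take a subbundle $F\subseteq TM$. If $F$ is involutive, the Lie bracket induces a flat $F$-connection on $TM/F$. Bott deduced from this connection that the real Pontryagin ring of $TM/F$ vanishes above twice the codimension \cite{Bott}. Hence some plane fields cannot be deformed into foliations. Thurston later reduced the existence of foliations on closed manifolds to homotopy theory \cite{Th74,Th76}.

Dirac structures \cite{Courant} generalise foliations, closed $2$-forms and Poisson structures. Jotz Lean \cite{Jotz} developed the corresponding calculus of connections. An isotropic subalgebroid of a Courant algebroid carries a Bott--Dorfman connection, and the integrability of a linear horizontal almost Dirac structure on a vector bundle is decided by the curvature of a Dorfman connection. These tools test a given structure. The question which corresponds to the work of Bott and Thurston is the following: which almost Dirac structures can be \emph{deformed} into Dirac structures?

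Our main result is that in high dimensions all of them can.

\begin{theorem}\label{main}
Let $M$ be a closed manifold of dimension $n\geq 7$ and let $H$ be a closed $3$-form on $M$. Every maximally isotropic subbundle of $TM\oplus T^*M$ is homotopic, through such subbundles, to a smooth $H$-twisted Dirac structure.
\end{theorem}

The homotopy classes in question are those of the sections of $O(TM)$, and they are stably classified by $KO^{-1}(M)$. In particular $F\oplus F^\circ$ is homotopic to a Dirac structure for every subbundle $F\subseteq TM$, including those excluded by Bott's theorem. The Dirac structures that we construct are singular in general. Our argument does not cover the dimensions $3$ to $6$, and we make no claim about paths of Dirac structures.

Dirac structures on surfaces and $3$-manifolds are described by Scott \cite{Scott}; on a surface, every almost Dirac structure is integrable. There are h-principles for regular Poisson structures under openness assumptions, due to Bertelson \cite{Bertelson} and to Fernandes and Frejlich \cite{FF}. Alekseev and Meinrenken \cite{AM} study topological invariants of almost Dirac structures through the orthogonal group. The neighbouring existence problem for Dirac complements does have obstructions, found by Ariel, Rubio and Zambon \cite{ARZ}. We know of no published existence theorem for arbitrary homotopy classes in higher dimensions.

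\medskip
The proof starts from a simple observation. A map $M\to O(N)$ is a family of constant Dirac structures on $\R^N$, hence a Dirac structure on $M\times\R^N$. So every class in $KO^{-1}(M)$ is integrable after adding auxiliary variables. We show that all but one of these variables can be removed by inserting hypersurfaces with generic data. The last variable can be traded for a nonsingular flow on $M$ that preserves the structure.

Such a flow cannot exist if the map to $O(N)$ has $n$ independent components somewhere. We therefore enlarge the target by models along real and complex projective hyperplanes. These models carry the homology of $O(N)$ but depend on very few variables. The remaining obstructions are the Euler characteristics of the strata of a transverse map, and we remove them by surgery.

Several tools are borrowed. The flat compactifications are in the spirit of Reeb's turbulisation and of \cite{CM}, and reflections in non-isotropic symmetries are familiar from T-duality \cite{CG}. Transversality for cell complexes is from \cite{BRS}, and the realisation of bordisms by homotopies is from \cite{HQ}. The link between Euler characteristics of strata and Stiefel--Whitney classes goes back to \cite{Sullivan}.

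\subsubsection*{Outline of the paper}
Section~\ref{prelim} collects the background. Section~\ref{reduction} removes the auxiliary variables except one. Section~\ref{target} builds the enlarged target, and Section~\ref{realise} constructs Dirac structures from maps to it. Section~\ref{euler} removes the Euler characteristics. Section~\ref{unstable} passes from $KO^{-1}(M)$ to the homotopy class itself. Two technical proofs are given in the appendices.

\subsubsection*{Notation and conventions}
The manifold $M$ is closed and connected, and $n\geq7$, except in Sections~\ref{prelim} and \ref{reduction}, where its dimension is arbitrary. We write $F^\circ$ for the annihilator of $F$, and $R_F$ for the orthogonal map which is $-1$ on $F$ and $1$ on $F^\perp$. The generator of $H^1(SO;\Z/2)$, and its pullbacks, are written $x_1$.

\section{Preliminaries}\label{prelim}
\subsection{Almost Dirac structures}
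The bundle $TM\oplus T^*M$ carries the pairing $\langle X+\alpha,Y+\beta\rangle=\alpha(Y)+\beta(X)$ and the bracket
\[\lb X+\alpha,Y+\beta\rb=[X,Y]+\pounds_X\beta-\mathbf i_Yd\alpha+\mathbf i_Y\mathbf i_XH.\]
An \textbf{almost Dirac structure} is a maximally isotropic subbundle. It is a \textbf{Dirac structure} if the tensor $\langle\lb\cdot\,,\cdot\rb,\cdot\rangle$ vanishes on it. Gauge transformations are homotopic to the identity and change $H$ by an arbitrary exact form \cite{SW}. Until Section~\ref{unstable} we take $H=0$.

Given a metric, almost Dirac structures correspond to sections $g$ of $O(TM)$ by $L=\{(1-g)w+(1+g)w^\flat\mid w\in TM\}$ \cite{Courant}. Thus $T^*M$ corresponds to $1$, and $F\oplus F^\circ$ to $R_F$. We call $\varepsilon=\det g$ the \textbf{parity}. It is $+1$ exactly when the projection of $L$ to $TM$ has even dimension.

\subsection{Auxiliary variables}
Put $A=\R^N\oplus(\R^N)^*$. An \textbf{$N$-structure} on $M$ is a translation invariant almost Dirac structure on $M\times\R^N$. Equivalently, it is a maximally isotropic subbundle $K\subseteq TM\oplus T^*M\oplus A$, or a section of $O(TM\oplus\R^N)$. Extending this section by the identity on a complementary bundle gives the \textbf{stable class} $[K]\in[M,O]=KO^{-1}(M)$.

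We write $\pr(K)$ for the projection of $K$ to $TM$, and $\ell(K)$ for the projection of $K\cap(T^*M\oplus A)$ to $A$. At each point $\ell(K)$ is a Lagrangian subspace of $A$, that is, an element of $O(N)$. It is not continuous in general.

\begin{lemma}\label{basic}
\begin{enumerate}
\item If $F$ is an involutive distribution of rank at most $2$, every almost Dirac structure containing $F^\circ$ is Dirac, for any $H$.
\item If $K_y$, $y\in Y$, is a smooth family of Dirac $N$-structures on $V$, then $K_y\oplus T^*Y$ is a Dirac $N$-structure on $V\times Y$.
\item If $e\in A$ is not null and $C\in C^\infty(M)$, the reflection in $e+dC$ preserves the bracket of invariant sections. In particular $O(A)$ acts on Dirac $N$-structures.
\item Let $W\subseteq A$ be isotropic and $K$ be Dirac with $K\cap W=0$. Then the reduction $(K\cap W^\perp+W)/W$ is Dirac. If $W=\R^{N-1}$, it is a $1$-structure of class $[K]$.
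\end{enumerate}
\end{lemma}
\begin{proof}
In (1) and (2), the tensor vanishes as soon as one argument lies in $F^\circ$, respectively $T^*Y$. It then descends to a bundle of rank at most $2$, respectively to the $K_y$.

For (3), the section $w=e+dC$ has constant norm and satisfies $\lb w,\cdot\rb=0$ and $\lb\xi,w\rb=d\langle\xi,w\rangle$. The claim follows by expanding the bracket with the Leibniz rule.

In (4) the constant sections of $W$ are central, so the bracket descends. Scaling $W$ by $t$ and $W^*$ by $t^{-1}$ deforms $K$, as $t\to0$, into the sum of its reduction and $W^*$.
\end{proof}

For $N=1$ we write $y$ for the auxiliary variable.

\begin{lemma}\label{descent}
Let $K$ be a Dirac $1$-structure and let $X$ be a vector field whose flow preserves $K$. Assume that $X\notin\pr(K)$ wherever $X\neq0$, and that $K=T^*M\oplus\R dy$ near the zeros of $X$. Then there is a Dirac structure $L$ on $M$ such that $\pr(L)\subseteq\pr(K)+\R X$ and $L\oplus\R dy$ is homotopic to $K$.
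\end{lemma}
\begin{proof}
The flow of $\partial_y-X$ on $M\times\R$ is free and proper, with quotient $M$. It preserves $K$, and $\partial_y-X$ lies nowhere in $K$. So $K$ pushes forward to a Dirac structure $L$. The homotopy is obtained by shearing $\partial_y-X$ to $\partial_y$ and scaling as in Lemma~\ref{basic}(4).
\end{proof}

\section{Reduction to one auxiliary variable}\label{reduction}
\begin{definition}
A smooth map $c\colon M\to\R^D$ \textbf{tames} a Dirac $N$-structure $K$ if $dc$ vanishes on $\pr(K)$, and the closure of $\{(c(m),\ell(K)_m)\mid m\in M\}$ in $\R^D\times O(N)$ has fibres of bounded finite cardinality over $\R^D$.
\end{definition}
For example, $T^*M\oplus\ell$ is tamed by $\ell$, for any smooth map $\ell\colon M\to O(N)$.

\begin{theorem}\label{plumb}
Let $c$ tame $K$, with $N\geq 2$. Then there is a Dirac $1$-structure $K'$ with $[K']=[K]$, which can be chosen with the following properties.
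\begin{enumerate}
\item If $d\kappa$ vanishes on $\pr(K)$ for a given map $\kappa\colon M\to M$, then $d\kappa'$ vanishes on $\pr(K')$ for a homotopic map $\kappa'$.
\item Let $X$ preserve $K$ and $c$, and have finitely many zeros, near which $c$ is constant. Assume $X\notin\pr(K)$ elsewhere. Then there is a vector field $X'$ with the same zeros, which preserves $K'$ and lies outside $\pr(K')$ elsewhere.
\item On finitely many given open sets on which $c$ is constant, $X'=X$, and $K'$ is the reduction along $\R^{N-1}$ of the image of $K$ under an element of $O(A)$.
\end{enumerate}
\end{theorem}

For a unit vector $u\in\R^N$, the reflection of $A$ in $u+u^\flat$ acts on Lagrangians by $g\mapsto gR_u$. We first show how to apply such reflections on one side of a hypersurface only. Given $u_1,\dots,u_{2N}$, put $\gamma^{(i)}=R_{u_1}\cdots R_{u_i}$.

\begin{lemma}\label{wall}
Let $K$ be a Dirac $N$-structure on $S$. There is a Dirac $N$-structure $\hat K$ on $[-1,1]\times S$ which equals $T^*\R\times K$ near $-1$ and $T^*\R\times K\gamma^{(2N)}$ near $1$. It is given by a pointwise formula in $K$. It satisfies $\pr(\hat K)\subseteq\R\partial_t\oplus\pr(K)$, and at each point $\ell(\hat K)=\ell(K)\gamma^{(i)}$ for some $i$.
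\end{lemma}
\begin{proof}
Let $e=u_1+u_1^\flat$ and let $a(t)$ increase from $0$ to $\pi/2$. Reflect $T\R\times K$ in the non-null section
\[\partial_t+\cos a(t)\,dt+\sin a(t)\,e.\]
Where $a=0$ the result is $T^*\R\times K$. Where $a>0$ it is also the reflection of $T\R\times K$ in $e+\cot a(t)\,dt$, because $\partial_t$ lies in $T\R\times K$. There it is Dirac by Lemma~\ref{basic}(3), and its $\ell$ is $\ell(K)R_{u_1}$. By continuity it is Dirac everywhere. At $a=\pi/2$ it is $T\R\times KR_{u_1}$.

The same construction for $K\gamma^{(2)}$ and $u_2$, read backwards, continues to $T^*\R\times K\gamma^{(2)}$. Repeat this $N$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{plumb}]
\emph{Step 1: the choice of reflections.} Let $\Delta(g)$ be the Gram determinant of $(1+g)|_{\R^{N-1}}$. It is nonzero exactly when the Lagrangian $g$ meets $\R^{N-1}$ trivially, and it does not vanish identically on either component of $O(N)$.

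Let $C_0$ bound the fibres in the definition of taming, and fix $\delta>0$. Cover $c(M)$ by finitely many lattice balls $B_a$ of a small radius, so that the half balls still cover. Each ball meets at most $C_1$ others, where $C_1$ depends only on $D$. By compactness, if the radius is small enough, all $\ell(K)_m$ with $c(m)\in B_a$ lie within $\delta$ of a set $G_a$ with at most $C_0$ elements.

Give each ball its own variables $u_1,\dots,u_{2N}\in S^{N-1}$, and order the balls. Consider the polynomials
\begin{equation}\label{conditions}
\Delta\bigl(g\,\gamma_{b_1}^{(i_1)}\cdots\gamma_{b_k}^{(i_k)}\bigr),\qquad g\in G_a,
\end{equation}
where $b_1<\dots<b_k$ are the balls meeting $B_a$, the exponent of $\gamma_a$ is $2N$, and the other exponents are arbitrary. Since $\gamma_a^{(2N)}$ ranges over $SO(N)$, their maxima have a positive lower bound. Their degrees are bounded, each involves at most $C_1+1$ balls, and each ball occurs in a bounded number $C_2$ of them.

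By compactness there is $\lambda>0$ such that any $C_2$ polynomials of this bounded degree on $(S^{N-1})^{2N}$ have a common point at which each has absolute value at least $\lambda$ times its maximum. Fix the variables ball by ball, applying this with the remaining variables of each polynomial placed at a maximum. All the numbers \eqref{conditions} are then bounded below by a positive constant independent of $\delta$. So for small $\delta$ they stay nonzero when $g$ is replaced by any $\ell(K)_m$ with $c(m)\in B_a$.

\emph{Step 2: the walls.} Treat the balls in order. Choose a function $\phi$ on $\R^D$ which is negative outside $B_a$ and positive on the half ball. We can arrange that $0$ is a regular value of $t=\phi\circ c$, and that $t\neq0$ on the open sets in (3) and at the zeros of $X$.

Identify a thin neighbourhood of $S=\{t=0\}$ with $I\times S$. Since $dt\in K$ and $X(t)=0$, the data $(K,c,\kappa,X)$ form a family of data on $S$ parametrised by $t$. Reparametrise this family so that it is constant on a smaller interval. By Lemma~\ref{basic}(2), all the assumptions persist. Over the smaller interval insert the structure of Lemma~\ref{wall}, and on the positive side replace $K$ by $K\gamma_a^{(2N)}$. Then $dc$ and $d\kappa$ still vanish on $\pr(K)$, and $X$ retains its properties.

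The stable class is unchanged. Indeed, add an auxiliary variable $y'$, and rotate the pair $(\partial_t,dt)$ in the formula of Lemma~\ref{wall} into $(\partial_{y'},dy')$. The modification then acts on the auxiliary variables alone and depends on a function $M\to[-1,1]$, which can be contracted to $-1$.

After all the balls are treated, every $\ell(K)_m$ is one of the products considered in Step 1. Hence $K\cap\R^{N-1}=0$, and Lemma~\ref{basic}(4) gives $K'$.
\end{proof}

\section{A model for the orthogonal group}\label{target}
\subsection{Distributions along a projective hyperplane}
Fix $m=2n+4$, and let $\mathbb F$ be $\R$ or $\C$. The complement of a point in $\mathbb FP^m$ is the total space of the normal bundle $V$ of $\mathbb FP^{m-1}$. We write $z$ for the fibre coordinate.

\begin{proposition}\label{models}
For some $N'$ and $D$, there are smooth families, indexed by $s\in[0,1]$, of maps $c^s\colon\mathbb FP^m\to\R^D$ and of subbundles $F^s$ of the sum of $\R^{N'}$ and the vertical bundle of $V$, with the following properties. The rank of $F^s$ is $\dim_\R\mathbb F$, and $F^s$ is oriented if $\mathbb F=\C$.
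\begin{enumerate}
\item $F^s$ is involutive on each $V_x\times\R^{N'}$. Outside a compact subset of $V$, it is a fixed subspace of $\R^{N'}$ and $c^s$ is constant.
\item $F^0$ is invariant under all $\mathbb F$-linear isometries between fibres of $V$, and $c^0=0$.
\item For $s$ near $1$, $F^s\subseteq\R^{N'}$ is independent of $s$. Its first Stiefel--Whitney class, respectively its Euler class, is a generator.
\item $dc^s$ vanishes on the projection of $F^s$ to $TV$. The closure of the set of triples $(s,c^s(v),F^s_v\cap\R^{N'})$ has fibres of bounded finite cardinality over the first two entries.
\end{enumerate}
\end{proposition}
The proof is in Appendix~\ref{appmodels}. By rescaling $V$, the compact subset can be squeezed into any neighbourhood of the hyperplane.

To a factor $\R P^m$ we attach the orthogonal map $R_{F^s}\oplus(-1)$. To a factor $S^1\times\C P^m$ we attach the sum of the rotation by $\varphi$ in $F^s$ and the rotation by $-\varphi$ in a fixed auxiliary plane. Here $\varphi\colon S^1\to\R/2\pi\Z$ has degree one and vanishes outside a small neighbourhood of a marked point. By Lemma~\ref{basic}(1), both maps define Dirac structures on the fibres of $V$, with auxiliary variables.

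\subsection{The target}
Put
\[P=\coprod_{r+3l\leq n-3}P_{r,l},\qquad P_{r,l}=(\R P^m)^r\times(S^1\times\C P^m)^l.\]
The direct sum of the above maps at $s=1$ defines $\iota\colon P\to SO(N)$, for $N$ large. Each factor $\R P^m$, $S^1$, $\C P^m$ has a \textbf{divisor}, namely the hyperplane or the marked point. The divisors cut $P$ into connected strata of codimension at most $n-3$. The open strata are contractible.

Suppose that $T$ is obtained from $P$ by attaching cells in order of increasing dimension. We define \textbf{transverse maps} $f\colon W\to T$ recursively, following \cite{BRS}. A map to $P$ is transverse if it is smooth and transverse to the strata. If $T=T_0\cup_aD^k$ with $a$ transverse, we require a submanifold $Y\subseteq W$ with a tubular neighbourhood $Y\times\R^k$ such that
\[f(y,v)=v\ \text{ for }|v|\leq1,\qquad f(y,v)=a(v/|v|)\ \text{ for }1\leq|v|\leq2.\]
Off $Y\times D^k$, the map must be a transverse map to $T_0$, whose tubes over $1<|v|\leq2$ are induced from those of $a$.

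Every map is homotopic to a transverse one: make it transverse to the centre of the last cell, expand a small disc around the centre, and use induction. So we can choose a finite complex $T$ with transverse attaching maps, and a homotopy equivalence relative to $P$ from $T$ to the mapping cylinder of $\iota$. Thus $T\simeq SO(N)$.

A smooth map to this cylinder will mean a function $s\colon W\to[0,3]$ together with smooth maps $f_P\colon\{s<2\}\to P$ and $\ell\colon\{s>1\}\to SO(N)$, such that $\ell=\iota\circ f_P$ where both are defined. The copy of $P$ is $s=0$. We choose the equivalence smooth on each cell and radially constant near its boundary, with $f_P$ transverse to the strata.

The \textbf{strata} of $T$ are the strata of $P$ and the cells, a $k$-cell having codimension $k$. Let $T_{<k}$ be the union of the strata of codimension less than $k$. A transverse map $f\colon M\to T$ decomposes $M$ into tubes $Y_\tau\times D^k$, one for each cell $\tau$, and a part $M_0$ mapped to $P$.

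\begin{definition}
The \textbf{pieces} of $f$ are the components of the $Y_\tau$, and the components of the preimages in $M_0$ of the strata of $P$, with thin neighbourhoods of the deeper strata removed.
\end{definition}

A piece is a compact manifold with corners. Its faces, and their intersections, are fibre bundles over pieces of higher codimension. So if all pieces of codimension greater than $k$ have Euler characteristic zero, the boundary of a piece of codimension $k$ has $\chi=0$. If that piece has odd dimension, it has $\chi=0$ itself.

\subsection{Homology}
A tilde denotes the double cover defined by $x_1$. The strata of $\tilde T$ are the components of the preimages of the strata of $T$.

\begin{lemma}\label{homology}
\begin{enumerate}
\item For any $f\colon M\to T$, the chain map $C_*(\tilde M)\to C_*(\tilde T,\tilde P)$ is equivariantly null-homotopic.
\item For $2\leq k\leq n-2$, the map $H_k(T_{<k};\Z/2)\to H_k(T;\Z/2)$ is onto. The same holds for $\tilde T$ when $1\leq k\leq n-2$ and $k\neq3$.
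\end{enumerate}
\end{lemma}
\begin{proof}
We use the following facts from \cite[\S3.D]{Hatcher}. The products of reflections
\[\R P^{i_1}\times\dots\times\R P^{i_r}\to SO,\qquad 0<i_1<\dots<i_r,\]
give a basis of $H_*(SO;\Z/2)$. All torsion in $H_*(SO;\Z)$ has order $2$. Modulo torsion, the Pontryagin ring is exterior on classes $a_{4i-1}$, represented by the space of plane rotations in $\R^{2i+1}$.

This last space is the generically two-to-one image of $S^1\times\mathrm{Gr}_2^+(\R^{2i+1})$, and this Grassmannian is a quadric, of degree $2$. So $a_{4i-1}$ is represented, modulo torsion and up to sign, by $S^1\times\C P^{2i-1}$. The extra rotation by $-\varphi$ in $\iota$ does not change this class, and it makes the map lift to $\Spin$.

Multiplication gives $SO\simeq\R P^\infty\times\Spin$. The projection to $\Spin$ multiplies by one more reflection, and it is onto in homology. Hence $H_k(\Spin;\Z/2)$ is generated by cycles with $r+1$ real factors, where $r(r+1)/2\leq k$. Since $r<k$ for $k\geq2$, and $r+1<k$ for $k\geq4$, this proves (2); note that $\Spin$ is $2$-connected.

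For (1), we find a closed manifold $P_0\to\Spin$, not connected, which is onto on $H_k(\,\cdot\,;\Z/2)$ for $k\leq n+1$ and on $H_k(\,\cdot\,;\Z)/\text{torsion}$ for $k\leq n$, and such that $\R P^m\times P_0\to SO$ factors up to homotopy through $P$. We take the cycles above. The factorisation needs $r+2\leq n-3$ when $r(r+1)/2\leq n+1$, which holds for $n\geq8$. It also needs $3l+1\leq n-3$ when $2l^2+l\leq n$, which holds for $n\geq7$.

For $n=7$, three real factors suffice. Indeed, in degrees $1$ to $8$ the only nonzero classes in $H^*(\Spin;\Z/2)$ are $x_3,x_5,x_3^2,x_7,x_3x_5$. On the product of the reflections in line bundles with classes $a$, $b$, $a+b$, the primitive class $x_j$ pulls back to $a^j+b^j+(a+b)^j$, which is nonzero for $j=3,5,7$.

The complex $C_*(\Spin)$ is equivalent to a sum of shifts of $\Z$ and of $\Z\xrightarrow{2}\Z$. The summands starting in degrees at most $n$ lift to $C_*(P_0)$, and the others live in degrees above $n$. After tensoring with $C_*(S^m)$, we see that every equivariant chain map from a free complex of dimension $n$ to $C_*(\tilde T)$ factors up to homotopy through $C_*(\tilde P)$.
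\end{proof}

\section{From transverse maps to Dirac structures}\label{realise}
\begin{theorem}\label{realisation}
Let $f\colon M\to T$ be transverse and let $\varepsilon=\pm1$. Assume that all pieces have Euler characteristic zero, except possibly those of codimension $0$ when $\varepsilon=1$. Then there is a Dirac structure $L$ on $M$ with stable class $[f\oplus\varepsilon]$. There is also a map $\kappa\colon M\to M$, homotopic to the identity, such that $d\kappa$ has rank at most $1$ on $\pr(L)$.
\end{theorem}
\begin{proof}
\emph{Step 1: the vector field.} We construct $X$ on the tubes $Y_\tau\times D^k$ by decreasing $k$, as the pullback of a vector field on $Y_\tau$. Near $\partial Y_\tau$ it is already given, nonsingular and tangent to the faces. Its total index on a component is therefore the Euler characteristic, so it extends without zeros.

We continue in the same way over the pieces in $M_0$. We require that $X$ preserve $|z_j|\circ f$ near the preimage of each projective divisor, and the circle coordinate near the preimage of each marked point. These are pointwise linear conditions, so $X$ extends from a piece to a neighbourhood by a partition of unity. If $\varepsilon=1$, we allow isolated zeros in the interior of the open pieces.

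Let $(s,f_P,\ell)$ be the composite map to the cylinder. Then $X$ preserves $s$, and it preserves $f_P$ and $\ell$ wherever $s>0$.

\emph{Step 2: a normal form.} The preimages $Z_j$ of the projective divisors under $f_P$ meet transversally. Choose a level $s_0\in(1,3/2)$ which is regular on all their intersections. Over a neighbourhood of $\{s\leq s_0\}$, choose tubular neighbourhoods of the $Z_j$ with fibre norms $|z_j|\circ f_P$, whose fibrewise scalings $m^j_t$ commute and preserve the other norms. Choose them so that $s$ is constant on the fibres near $s_0$. They are constructed from the deepest intersection outwards, like the control data of \cite{Mather}.

Fix $j$, and write $m_t^P$ for the corresponding scaling in $P$. The data
\[(m^j_t)^*X,\qquad s\circ m^j_t,\qquad (m_t^P)^{-1}\circ f_P\circ m^j_t\]
extend smoothly to $t=0$, and they have the invariance properties of Step~1 for each $t$. Substitute for $t$ a function of $|z_j|$ and $s$ which is $0$ near $Z_j\cap\{s\leq s_0\}$ and $1$ outside a slightly larger set. We let it depend on $s$ only near the level $s_0$. The invariance properties persist.

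Do this for each $j$. On thin tubes over $\{s\leq s_0\}$, the field $X$ is now linear and preserves the norms, $s$ is constant on the fibres, and $f_P$ maps fibres isometrically onto fibres of $V$.

\emph{Step 3: the Dirac structure.} Squeeze the models into these thin tubes, and the support of $\varphi$ into the region where $X$ preserves the circle coordinate. This changes $\iota$ by a homotopy, which we absorb in the range $3/2<s<2$.

Over $\{s\leq1\}$, let $K$ be the product of the pullbacks of the models with parameter $s$, and of the cotangent bundle in the remaining directions. Over $\{s\geq1\}$ put $K=T^*M\oplus\ell$. Add one auxiliary variable with the constant structure $\varepsilon$. By Lemma~\ref{basic}(2), $K$ is Dirac. Raising the parameter of the models to $1$ shows that $[K]=[f\oplus\varepsilon]$.

The flow of $X$ preserves $K$. Where $s>0$, this holds because $X$ preserves $f_P$ and $\ell$. Where $s=0$, it follows from Proposition~\ref{models}(2). Moreover $\pr(K)$ is tangent to the fibres of the tubes, and $X$ is not.

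Let $c$ have the following components: $s$; the pullbacks of the maps $c^s$ and $e^{i\varphi}$, cut off in $3/2<s<2$; and $\ell$, cut off in $1<s<3/2$. For $s>1$ we read $c^s$ as $c^1$. Then $X$ preserves $c$. The Lagrangian $\ell(K)$ of a factor is determined by $\varphi$ and $F^s\cap\R^{N'}$, so $c$ tames $K$ by Proposition~\ref{models}(4). Let $\kappa$ collapse the fibres of the thin tubes over $\{s\leq1\}$.

Apply Theorem~\ref{plumb}. Near a zero of $X$, the resulting $1$-structure is the sum of $T^*M$ and a constant line, and this line is $\R dy$ because $\varepsilon=1$. Now apply Lemma~\ref{descent}.
\end{proof}

\begin{remark}\label{local}
Theorem~\ref{plumb}(3) describes the final $1$-structure $K$ on two kinds of open sets.

Where $f$ is constant, with value in an open stratum, $K$ is the sum of $T^*M$ and a constant line. There $L=T^*M$ if $\varepsilon=1$, and $L$ is the line field $\R X$ if $\varepsilon=-1$.

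Where $f$ maps into $P_{1,0}$, the same holds outside a thin tube around a hypersurface $Z$. In the tube, $K$ is the product of $T^*Z$ with a loop $K_t$ in $O(\R\partial_t\oplus\R\partial_y)$. This loop has odd winding number, because $Z$ is dual to $x_1$. The structure $L$ is obtained by replacing $\partial_y$ with $X$.

In both cases $\pr(L)$ has dimension at most $2$.
\end{remark}

\section{Removing the Euler characteristics}\label{euler}
\begin{theorem}\label{topology}
Let $g$ be a section of $O(TM)$ of parity $\varepsilon$, and let $f\colon M\to T$ represent the stable class of $g\oplus\varepsilon$. Then $f$ is homotopic to a map satisfying the assumptions of Theorem~\ref{realisation}. If $f$ is already a transverse map into $P$ near a finite union of circles, it can be left unchanged there.
\end{theorem}
All the homotopies below can be supported away from the given circles, and we do not mention them again.

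\subsection{Pieces of small dimension}
\begin{proposition}\label{small}
The map $f$ is homotopic to a transverse map with no pieces of dimension $0$, whose pieces of dimension $2$ all have $\chi\geq0$.
\end{proposition}
\begin{proof}
Pieces of dimension at most $2$ come from cells only. Let $T^{(j)}$ be the union of $P$ and the cells of dimension at most $j$. Choose a handle decomposition of $M$ with one $n$-handle, and make $f$ cellular.

By Lemma~\ref{homology}(1), the chain map from $C_*(\tilde M)$ to $C_*(\tilde T,\tilde T^{(n-3)})$ is null-homotopic. The chain groups of this pair are the groups $\pi_j(T^{(j)},T^{(j-1)})$, so every chain homotopy is induced by a cellular homotopy. We may thus assume that the chain map is zero. For $j=n-2,n-1,n$ in turn, we can then compress the $j$-handles into $T^{(j-1)}$.

We may assume that $f$ is transverse on the $(n-1)$-handles $D^{n-1}\times I$ and independent of the coordinate in $I$. There the preimage of the centres of the $(n-2)$-cells is a union of annuli. The preimage of the centres of the $(n-1)$-cells is a union of circles inside the $n$-handle.

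Remove the tubes around these circles from the $n$-handle. What remains is a simply connected parallelisable manifold $B$, mapped to $T^{(n-2)}$, and $\pi_2T^{(n-2)}=\pi_2SO=0$. By Lemma~\ref{surgery}, we can arrange that the preimage in $B$ of the centres of the $(n-2)$-cells consists of discs, annuli, spheres and tori. Gluing these to the annuli above gives surfaces with $\chi\geq0$.
\end{proof}

\subsection{A parity condition}
Let $T'=T$ if $x_1\neq0$ on $M$. Otherwise let $T'=\tilde T$, and lift $f$. In both cases $f$ is onto on fundamental groups. Let $P'\subseteq T'$ be the part over $P$. Put $k_0=1$ in the first case and $k_0=3$ in the second.

Let $C_k$ be the $\Z/2$-vector space spanned by the strata of $T'$ of codimension $k$. The boundary of such a stratum counts the strata of codimension $k-1$ met by its normal sphere. Counting intersections, a cocycle $u\colon C_k\to\Z/2$ defines a class $[u]\in H^k(T';\Z/2)$, which vanishes on $T'_{<k}$.

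Fix $k\geq1$ with $d=n-k$ even and $d\geq2$. Assume that all pieces of codimension greater than $k$ have $\chi=0$. Put
\[\zeta=\sum_Y\chi(Y)\,\sigma_Y\in C_k,\]
where $Y$ runs over the pieces of codimension $k$ and $\sigma_Y$ is the stratum of $Y$.

\begin{lemma}\label{parity}
If $u$ is a cocycle and $[u]=0$, then $u(\zeta)=0$.
\end{lemma}
\begin{proof}
The claim holds for coboundaries, since the boundary of a piece of codimension $k-1$ has even Euler characteristic. We next show that, after adding a coboundary, $u$ vanishes on the strata of $P'$.

The closures of the strata of $P_{r,l}$ represent distinct square-free monomials in cohomology. So if $T'=T$, or if $r=0$, then $u$ already vanishes on them. Now consider the connected double cover of $P_{r,l}$, $r\geq1$, which is defined by the sum $a_1+\dots+a_r$ of the real generators. A stratum lying in a real divisor has connected preimage. Any other stratum has two lifts, and the cocycle condition forces $u$ to agree on them. Hence $u$ is pulled back from a square-free polynomial. By the Gysin sequence, this polynomial is divisible by $a_1+\dots+a_r$, and the quotient then involves no $a_j$. Choose one lift of the stratum of each monomial of the quotient. The coboundary of the sum of these lifts equals $u$ on this component.

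So assume that $u$ is supported on cells. Then $f^*[u]$ is dual to a cycle $S\subseteq M$. It is the union of the $Y_\tau$ with $u(\tau)=1$ and, for each cell $\omega$ of dimension $j>k$, of the product of $Y_\omega$ with the cone on the corresponding cycle in $S^{j-1}$. That cycle has dimension $j-k-1$, and the Stiefel manifold $V_k(\R^j)$ is $(j-k-1)$-connected. By induction on the cells, there are thus $k$ independent vector fields along $S$ which are tangent to the disc factors.

Step 1 of the proof of Theorem~\ref{realisation} gives one more vector field, tangent to the other factors. Its only zeros on $S$ lie on the $Y_\tau$, with total index $\chi(Y_\tau)$. Therefore
\[u(\zeta)=\langle w_d(TM),[S]\rangle=\langle w_d(TM)\cup f^*[u],[M]\rangle=0.\qedhere\]
\end{proof}

\begin{proposition}\label{moves}
Assume that $\zeta$ is a boundary. If $d=2$, assume also that the pieces of codimension $k$ have $\chi\geq0$. Then $f$ is homotopic to a transverse map all of whose pieces of codimension at least $k$ have $\chi=0$.
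\end{proposition}
\begin{proof}
We use the following move. Suppose that on an embedded $D^k\times D^d$, which avoids the deeper pieces, $f$ depends only on the first factor and is given there by $\phi$. Let $\phi_t$ be a transverse homotopy relative to the boundary, with $\phi_1=\phi$. Replace $f$ by $(x,w)\mapsto\phi_{|w|}(x)$. The only new pieces of codimension greater than $k$ are spheres $S^{d-1}$, which have $\chi=0$. After each move we restore transversality to the shallower strata, which does not affect the pieces of codimension at least $k$.

First let $k\geq2$. Apply the move with $\phi$ constant and $\phi_0$ the normal sphere of a stratum of codimension $k+1$. This adds the boundary of that stratum to $\zeta$. The new pieces of codimension $k$ are discs, spheres and cylinders $S^{d-1}\times I$. So we may assume $\zeta=0$.

The pieces with odd $\chi$ now come in pairs $Y,Y'$ over the same stratum. We join them as in the proof of Hopf's degree theorem. Deform $f$ so that a normal disc of $Y$ and one of $Y'$ have the same image. Connect corresponding boundary points by an arc which avoids the pieces of codimension at least $k$, and whose image is a null-homotopic loop. This is possible because $f$ is onto on $\pi_1$. Deform $f$ near the arc, radially in the normal directions, to make it constant there. This creates pieces of codimension at least $k$ only if $k=2$, and these are spheres $S^{n-2}$. The two discs and a band along the arc form a $k$-disc on which $f$ is symmetric under a reflection. The move for the folding homotopy replaces $Y$ and $Y'$ by their connected sum. Thus all the Euler characteristics become even.

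Now let $k=1$. The boundary of each open piece has even Euler characteristic, so the pieces with odd $\chi$ form a mod $2$ cycle in the dual graph. Hence there is an arc, with both ends in one open piece, which crosses each piece $Y$ of codimension one a number of times congruent to $\chi(Y)$. Its image closes up to a loop on which every cocycle $u$ takes the value $u(\zeta)=0$. The components of $T'_{<1}$ are contractible, so every class in $H^1(T';\Z/2)$ is of the form $[u]$, and the loop is null-homotopic. The move for a null-homotopy removes a disc at each crossing and adds cylinders. Again all the Euler characteristics become even.

Finally, near a point of a piece $Y$, the map $f$ factors through $k$ normal coordinates. By changing the first of them on a compact set, we can replace $Y$ by its connected sum with $S^1\times S^{d-1}$ or, if $d\geq4$, with $S^2\times S^{d-2}$. This changes $\chi$ by $-2$ or $+2$. If $d=2$, all the steps above have kept $\chi\geq0$, so only the first operation is needed.
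\end{proof}

\subsection{Proof of Theorem~\ref{topology}}
Start with Proposition~\ref{small} and use decreasing induction on $k$. If $n-k$ is odd, there is nothing to do. If $n-k$ is even and $k\neq0,k_0$, then every cocycle has $[u]=0$ by Lemma~\ref{homology}(2). So $\zeta$ is a boundary by Lemma~\ref{parity}, and Proposition~\ref{moves} applies.

\emph{The case $k=k_0$.} Here $n$ is odd. The group $H^{k_0}(T';\Z/2)=\Z/2$ is detected by the generator $g_0\colon S^{k_0}\to T'$, which is complex or quaternionic multiplication. Suppose that $\zeta$ is not a boundary. Form the connected sum $M'$ of $M$ with $M_1=S^{k_0}\times\R P^{d}$, the latter being mapped to $T'$ by $g_0$. Since $\chi(\R P^d)=1$, Lemma~\ref{parity} shows that $\zeta$ is a boundary for $M'$. The induction can then be completed on $M'$. By Theorem~\ref{realisation} with $\varepsilon=1$, the stable class on $M'$ is represented by a section of $O(TM')$.

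This is impossible. For a section $h$ of $O(TM'\oplus\R)$, let $o(h)\in\Z/2$ be the intersection number of the sections $hv$ and $-v$ of the sphere bundle, where $v$ spans $\R$. It depends only on the stable class. Indeed, two representatives differ by a multiple of $[TS^{n+1}]\in\pi_nO(n+1)$, and this class has even degree in $\pi_nS^n$. Clearly $o$ vanishes on sections of $O(TM')$.

On $M$, the class of $f$ is represented by $g$, or by $gR_X$ for a nonsingular vector field $X$. So $M$ contributes $0$. On $M_1$, parallelise $S^{k_0}$ and take $h=g_0\oplus1$. The two sections meet cleanly along one copy of $\R P^d$, with excess bundle $T\R P^d$. So $M_1$ contributes $1$, a contradiction. Hence $\zeta$ is a boundary.

\emph{The case $k=0$.} We only need to consider $n$ even and $\varepsilon=-1$. Then $g$ reverses the orientation of the fibres of $TM$, so the twisted Euler class equals its negative and $\chi(M)=0$. The Euler characteristics of the open pieces therefore add up to $0$. Adding a trivial $1$-handle to a piece of codimension one keeps its $\chi$ equal to zero. It transfers one unit of Euler characteristic between the adjacent open pieces, in either direction. Since $M$ is connected, we can make them all zero.\qed

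\section{The homotopy class}\label{unstable}
We now prove Theorem~\ref{main}. Let $g$ be the given section of $O(TM)$, of parity $\varepsilon$, and let $f$ be as in Theorem~\ref{topology}.

Choose disjoint circles $\gamma_1,\dots,\gamma_p$, $p\geq1$, which generate the kernel of $x_1$ on $H_1(M;\Z)$, and make $f$ constant near them. If $x_1\neq0$, choose another circle $\gamma_0$ with $x_1(\gamma_0)=1$, and map a neighbourhood of it transversally to $P_{1,0}$. For $\varepsilon=1$ let $\gamma_0$ lie in the preimage $Z$ of the divisor. For $\varepsilon=-1$ let it cross $Z$ once.

Theorems~\ref{topology} and \ref{realisation} give $K$, $X$ and a Dirac structure $L$ with the stable class of $g$. We may assume that $X$ has no zeros near the circles. We correct $L$ near these circles, where it is described by Remark~\ref{local}.

\subsection{The ambiguity}
Let $G$ be the fundamental group of the space of sections of the bundle with fibre $O/O(n)$ associated to $TM$. An element of $G$ is a section of $O(TM)$ together with a stable null-homotopy, and $g$ is homotopic to the product of such a section with $L$. The fibre is $(n-1)$-connected. So $G$ is abelian, and there is an exact sequence
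\[\pi_{n+1}(O/O(n))\to G\xrightarrow{\ \nu\ }H_1(M;\Lambda),\]
where $\Lambda=\Z$ for $n$ even and $\Lambda=\Z/2$ for $n$ odd. The group on the left is generated by the Hopf class of $S^n=O(n+1)/O(n)$ and, if $n$ is even, by any class which is nonzero in $\pi_{n+1}(O/O(n+1))=\Z/2$.

The inclusion of $S^n$ maps the framed bordism group $\Omega_1^{\rm fr}(M)$ to $G$. Let $G_0$ be the image of the framed bordism of the neighbourhoods of $\gamma_1,\dots,\gamma_p$. It contains the Hopf class, and $\nu(G_0)=\ker x_1$. It therefore suffices to realise the following by modifications with disjoint supports:
\begin{enumerate}
\item every element of $G_0$;
\item for $n$ even, one class supported in a ball and nonzero in $\pi_{n+1}(O/O(n+1))$;
\item if $x_1\neq0$, one class $\delta$ with $x_1(\nu\delta)=1$.
\end{enumerate}

\subsection{The modifications}
(1) Compactly supported changes of a nonsingular vector field $Y$ are classified by $\Omega_1^{\rm fr}$. The section of $O(TM)$ given by the class of a change from $Y$ to $Y'$ is $(R_{Y'}R_Y)^{\pm1}$. If $\varepsilon=-1$, then $L$ is a line field near $\gamma_i$, and we simply change it.

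If $\varepsilon=1$, then $L=T^*M$ near $\gamma_i$. Let $S\times I$ be a collar of the boundary of a tube around $\gamma_i$, and let $Y_1,Y_2$ be nonsingular vector fields on $S$. Let $Y$ turn from $\partial_t$ to $-\partial_t$ through $Y_1$, and then back through $Y_2$. The section $R_YR_{\partial_t}$ is Dirac by Lemma~\ref{basic}(1). It realises the difference class of $Y_1$ and $Y_2$, which is an arbitrary element of $\Omega_1^{\rm fr}(S)$.

(2) Apply Theorem~\ref{plumb} on $S^3$ to a generator of $\pi_3SO$ which is constant on an open set. This gives a Dirac $1$-structure $K_3$ on $\R^3$, of parity $\varepsilon$, which is constant outside a ball and represents a generator. In a small ball near $\gamma_1$, insert $T^*S^{n-3}\times K_3$ along the standard $S^{n-3}\times D^3$. Choose $X$ tangent to the odd sphere $S^{n-3}$ there. It extends to the rest of the ball without zeros, and Lemma~\ref{descent} applies.

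The same insertion along a hemisphere $D^{n-2}\times D^3\subseteq\R^{n+1}_+$ is a stable null-homotopy. It sends the vertical unit vector to its negative only over the pole of the hemisphere. So its degree in $S^{n+1}$ is, up to sign, the degree of the generator under $\pi_3SO(4)\to\pi_3S^3$, which is odd.

(3) It suffices to compute $\nu\delta$ on a normal disc of $\gamma_0$. There are three cases.

If $\varepsilon=1$, then near $\gamma_0$ the structure $L$ is a rotation in the plane spanned by $\partial_t$ and $X$. Change $X$ on $Z$ by a twist of degree one along $\gamma_0$. The result is Dirac by Lemma~\ref{basic}(1). Turning $X$ to $\partial_y$, and then to the new field, gives a stable null-homotopy of the change. Its degree on a normal disc is the winding number of $K_t$, which is odd.

If $\varepsilon=-1$ and $n$ is even, then $L$ is a line field near $\gamma_0$. Change it by a twist of degree one along $\gamma_0$. Such a twist closes up around $\gamma_0$, because $-1$ preserves the orientation of $S^{n-1}$. The underlying line bundle is unchanged, and so is the stable class. On a normal disc the change is $\pm[TS^n]\in\pi_{n-1}O(n)$. This class has infinite order, so $\nu\delta=\pm\gamma_0$.

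If $\varepsilon=-1$ and $n$ is odd, we perform the insertion (2) along $S^{n-4}\times D^3$ in each normal disc of $\gamma_0$. Where $\gamma_0$ crosses $Z$, we must combine $K_3$ with $K_t$. Take their product, which has two auxiliary variables. Reduce it along a null vector $e+e'$, where $e$ is positive in the first auxiliary plane and $e'$ is negative in the second. This vector never lies in the product, so Lemma~\ref{basic}(4) applies.

Where one factor is constant, the reduction is the other factor, moved by a fixed isometry of the auxiliary plane. We normalise it to be $K_t$ where $K_3$ is constant. On both sides of $Z$ it is then the same isometric copy of $K_3$, and we use this copy along the rest of $\gamma_0$. Take $X$ tangent to the bundle of spheres $S^{n-4}$, and independent of $t$ and tangent to $Z$ at the crossing. It extends without zeros, since $\chi(S^{n-4})=0$. The bundle of hemispheres gives a stable null-homotopy, whose degree on a normal disc is odd by the computation in (2).

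\medskip
Thus we obtain a Dirac structure $L$ homotopic to $g$.

\subsection{The $3$-form}
Away from the modifications, $d\kappa$ has rank at most $1$ on $\pr(L)$, so $\kappa^*H$ vanishes on $\pr(L)$. The form $\kappa^*H$ is exact on tubular neighbourhoods of the circles. Subtract an exact form supported in these neighbourhoods, so that the result $H'$ vanishes on smaller ones containing all the modifications. In between, $\pr(L)$ has dimension at most $2$ by Remark~\ref{local}.

Hence $H'$ vanishes on $\pr(L)$ everywhere, and $L$ is an $H'$-twisted Dirac structure. Since $H'$ is cohomologous to $H$, a gauge transformation finishes the proof of Theorem~\ref{main}.\qed

\appendix
\section{Proof of Proposition~\ref{models}}\label{appmodels}
Embed $V$ isometrically in a trivial bundle $\mathbb F^{m'}$, and take $\R^{N'}=\mathbb Fq\oplus\mathbb F^{m'}$. Embed the base in a Euclidean space, and write $x$ for the base point. All families below are chosen stationary near the ends of each stage. Let $\beta(s)$ vanish at $s=0$ and be positive for $s>0$. Let $\psi(r)$ vanish for $r\leq1$, increase strictly on $[1,3]$ and be constant afterwards. Let $\lambda(r)$ have compact support and equal $1$ for $r\leq3$.

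\subsection{The real case}
Let $u$ be the unit vector of $V_x$ which defines the coordinate $z$. Let $F$ be spanned by
\[\alpha(z)\partial_z+\xi(z)q+\eta(z)u,\]
with $\alpha,\eta$ even and $\xi$ odd. This line does not depend on the sign of $u$.

At $s=0$, let $\alpha$ be positive exactly on $(-1,1)$, let $\xi=\operatorname{sign}z$ for $|z|\geq1$, and let $\eta=0$. First increase $\eta$ to a function which is positive on $[-2,2]$ and supported in $(-3,3)$. Then deform $\xi$ inside $(-2,2)$ until it vanishes on $[-1,1]$. Finally scale $\alpha$ to $0$. At the end, the projection of $q$ to $F$ changes sign once on each fibre, so $w_1(F)\neq0$.

For $|z|\geq1$, let $p_F$ be the orthogonal projection onto $F\subseteq\R^{N'}$. Put
\[c^s=\beta(s)\bigl(\lambda(|z|)x,\ \psi(|z|)-\psi(3),\ \psi(|z|)(p_F-p_{\R q})\bigr).\]
For $s>0$, this determines $F$ where $|z|>1$. Over $|z|\leq1$, the only subspaces $F\cap\R^{N'}$ are $0$, the two end lines and $V_x$. For $s$ near $0$ they are $0$ and $\R q$. This proves (1)--(4).

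\subsection{The complex case: data on circles}
Use polar coordinates $(r,\theta)$ on $V_x$. Let $\Psi$ and $a$ be $\R^{N'}$-valued functions on the unit circle, and let $\alpha\geq0$ be a real function on it. Assume that $\alpha\,\partial_\theta\Psi=0$, that $\Psi\neq0$, and that $\Psi$ and $a$ are independent wherever $\alpha=0$. Then
\begin{equation}\label{circle}
F=\operatorname{span}(\Psi,\ \alpha\partial_\theta+a)
\end{equation}
is involutive, also when the data depend on $r$. We construct such data for which $F\cap\R^{N'}$ takes only finitely many values on each circle.

Cover the base by finitely many small balls $U_j$, each meeting a bounded number of others, with unit sections $u_j$ whose relative phases are nearly constant. After multiplying the $u_j$ successively by suitable constants, we can choose four short arcs of a fixed length, centred at the points $i^ku_j$, so that arcs belonging to different $j$ are disjoint on overlaps.

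Let $\Pi_j(\theta)$ run once around the square with vertices $(\pm1\pm i)u_j$. It traverses the side with outer normal $i^ku_j$ while $\theta$ crosses the middle third of the corresponding arc, and it rests otherwise. Put $\Pi=\sum w_j\Pi_j$, for a partition of unity $w_j$.

Choose a unit field $e(\theta)\in V_x$, close to the unit tangent of the circle and odd under $\theta\mapsto\theta+\pi$. Let it equal $i^{k+1}u_j$ on the arcs over a neighbourhood of the support of $w_j$. Then
\[\partial_\theta\Pi=v\,e\ \text{ with }v\geq0,\qquad \langle e,i\Pi\rangle>0.\]
Choose an even function $\alpha_1\geq0$ which vanishes near the support of $v$, and vanishes only within these arcs.

Define a path $\mathcal D(t)$, $0\leq t\leq4$, of triples $(\Psi,\alpha,a)$ by interpolating linearly, after reparametrisation, between
\[(q,0,iq),\quad(q,1,0),\quad(q,1,e),\quad(q,\alpha_1,e),\quad(\Pi,\alpha_1,e).\]
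In the last stage, $\Psi=(1-\tau)q+\tau\Pi$. Where $\alpha>0$, the space $F\cap\R^{N'}$ is the line $\R\Psi$. Where $\alpha=0$, it is the plane spanned by $\Psi$ and $a$. In each fibre, $\Psi$ takes boundedly many values on the closure of $\{\alpha>0\}$. On $\{\alpha_1=0\}$, the field $e$ takes boundedly many values and $\Psi$ moves only along $e$.

We build $\tau$, the $w_j$ and the speeds of the $\Pi_j$ from the function $e^{-1/t}$. Then all the derivatives of $\mu=\tau v$ satisfy estimates
\begin{equation}\label{logtame}
|\partial^I\mu|\leq C\mu\,(1+|\log\mu|)^C.
\end{equation}

\subsection{The complex case: filling the disc}
For $1\leq t\leq4$, we extend $\mathcal D(t)$ to the disc $r<1$. Put $h=e^{-1/(1-r)}$ and $b=e^{1/(1-r)^2}$. Near $r=1$ define
\[\Phi=b\,\Psi+\Psi_0,\qquad \Psi_0(r,\theta)=\frac12\int_{\theta-\pi}^{\theta}\frac{a}{\alpha+h}\,d\theta',\]
and cut $\Phi$ off radially near $r=0$. Let $F$ be the graph of $d\Phi$. It is involutive and meets $\R^{N'}$ trivially.

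Since $a$ is odd and $\alpha$ is even, $\partial_\theta\Phi=a/\alpha'$, where
\[\alpha'=\frac{\alpha+h}{1+b\mu(\alpha+h)}.\]
So $F$ is spanned by $\alpha'\partial_\theta+a$ and $\Psi+(\partial_r+\partial_r\Psi_0)/b'$. The last term is flat at $r=1$, because $b'$ dominates all powers of $1/h$.

We claim that $\alpha'-\alpha$ is flat too. Off the support of $\mu$ it equals $h$. Near that support $\alpha=0$, so $\alpha'=h/(1+U)$ with $U=bh\mu$. Separating the cases $\mu\geq b^{-2}$ and $\mu<b^{-2}$, we see from \eqref{logtame} that each derivative of $U$ is at most $C(1+U)(1-r)^{-C}$. Hence the derivatives of $(1+U)^{-1}$ grow at most polynomially in $(1-r)^{-1}$, which proves the claim. Thus $F$ extends smoothly across $r=1$ by \eqref{circle}.

For $r\geq1$ use the data $\mathcal D(t\,\lambda_0(r))$, where $\lambda_0=1$ for $r\leq3/2$ and $\lambda_0=0$ for $r\geq2$. At $t=1$, this gives a rotation invariant distribution $F^0$ which does not depend on $x$. As $s$ increases, let $t$ run from $1$ to $4$.

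Three stages remain. At $t=4$ the map $\Phi$ takes values in $V_x$. Since $\langle e,i\Pi\rangle>0$, it embeds a collar of $r=1$ as a neighbourhood of infinity. The group of diffeomorphisms of the disc which are the identity near the boundary is contractible \cite{Smale}. So these embeddings extend to a smooth family of diffeomorphisms from the open disc to $V_x$. First deform $\Phi$ linearly to this family.

Next deform $a$ linearly to $i\Psi$ for $r\geq3/2$, cutting the deformation off in $1<r<3/2$. This is allowed because $\langle a,i\Psi\rangle\geq0$. Now $F$ projects injectively to $\R^{N'}$. Finally scale its component tangent to $V$ down to $0$.

At the end $F=V_x$ for $r\leq3/2$, and $F=\C\Psi$ further out. Since $\Pi$ has degree one, the projection of $q$ to $F$ has total index $\pm1$ on each fibre. So the Euler class of $F$ is a generator. Put
\[c^s=\beta(s)\bigl(\lambda(r)x,\ \psi(r)-\psi(3),\ \psi(r)(\Psi-q)\bigr).\]
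Its differential vanishes on the projection of $F$, because $\alpha\,\partial_\theta\Psi=0$.

For $s>0$, a level set of $c^s$ is of one of three kinds. It is a closed unit disc, or it lies in a circle and $\Psi$ is constant on it, or it lies in the region where $F=\C q$. The finiteness statements above bound the number of subspaces $F\cap\R^{N'}$, and of their limits, over each of them. For $s$ near $0$, the only subspaces are $0$, $\R q$ and $\C q$. This proves (1)--(4).\qed

\section{Surgery on surfaces}
The following is a special case of the method of \cite{HQ}.

\begin{lemma}\label{surgery}
Let $B$ be a compact, simply connected, parallelisable manifold of dimension $n\geq7$. Let $Q$ be a space with $\pi_2Q=0$, obtained by attaching $(n-2)$-cells to a subspace. Let $f\colon B\to Q$ be transverse to the centres of these cells. Then $f$ is homotopic relative to $\partial B$ to a map for which the preimage of the centres consists of discs, annuli, spheres and tori.
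\end{lemma}
\begin{proof}
Let $E$ be the space of pairs consisting of a point $p\in B$ and a path from $f(p)$ to a centre. Its components are simply connected. The preimage $Y$ of the centres is a stably framed surface with a canonical map to $E$.

In each component of $E$, an even number of the boundary circles of $Y$ carry the non-bounding framing. So $\partial Y$ also bounds a union of framed discs and annuli in $E$. The second framed bordism group of a simply connected space is generated by spheres and by the Lie framed torus. Hence there is a framed bordism $W\to E$, relative to the boundary, from $Y$ to a surface of the required kind.

Embed $W$ in $B\times I$, extending $Y\times0$ and $\partial Y\times I$. Its normal bundle has rank $n-2>3$, so the stable framing comes from a framing. The paths define a map $\hat f\colon B\times I\to Q$ which equals $f$ on $J=B\times0\cup\partial B\times I$, and which is the projection onto the cells on a tube around $W$.

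Let $B'$ be the complement of the open tube, and let $J'\subseteq B'$ be the union of $J\cap B'$ and the sphere bundle of the tube. Then $\hat f(J')$ misses the centres. The space $B'$ is simply connected, and by excision
\[H^j(B',J')\cong H^{j-1}(W,W\cap J)=0\qquad\text{for }j>4,\]
with any coefficients. The pair formed by $Q$ and the complement of the centres is $(n-3)$-connected, and $n-3\geq4$. By obstruction theory, $\hat f|_{B'}$ can be pushed off the centres relative to $J'$. The restriction to $B\times1$ is the required map.
\end{proof}

\end{document}
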